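\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\Ah}{\cA^{\heartsuit}}
\newcommand{\Ae}{\cA^{\mathrm{ell}}}
\newcommand{\Mss}{\cM^{d,\mathrm{ss}}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\xcoch}{\mathbb{X}_*}
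\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spr}{Spr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Gr}{Gr}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{problem}[subsection]{Problem}
\numberwithin{equation}{section}

\title{Fundamental groups of affine Springer fibers and Hitchin fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H60, 14F35, 14D24, 14M15}

\begin{document}

\begin{abstract}
We compute the fundamental group of every fiber of the Hitchin fibration of a complex reductive group, including the fibers with non-reduced cameral curve. The twisting line bundle is either the canonical bundle in genus at least three, or has large even degree. The group is abelian, and its characters of finite order are the torsion points of the Prym of the Langlands dual group. For $GL_n$ it is the first homology of the spectral curve.

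For reduced cameral curves, we use Ng\^o's product formula and the simple connectedness of affine Springer fibers. The other fibers are reached by deforming the cameral curve and applying a purity theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over $\CC$, with Lie algebra $\fg$ and Langlands dual group $\check G$. Let $F=\CC((t))$ and $\cO=\CC[[t]]$. A parahoric subgroup $\bP\subset G(F)$ and an element $\gamma\in\fg(F)$ determine the \emph{affine Springer fiber}
\[
\Spr_{\bP,\gamma}=\{g\bP\in\Fl_{\bP}=G(F)/\bP\mid\Ad(g^{-1})\gamma\in\Lie\bP\}.
\]
Kazhdan and Lusztig \cite{KL} introduced these spaces and studied their connected components. An example of Bernstein and Kazhdan, in the appendix to \cite{KL}, has an irreducible component that maps onto an elliptic curve. Nevertheless, the following holds.

\begin{theorem}[Local Theorem]\label{th:loc}
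For all $\gamma$ and $\bP$, every connected component of $\Spr_{\bP,\gamma}$ is simply connected.
\end{theorem}

We obtain this from a topological version of a theorem of Horrocks \cite{Ho} on $\Ga$-actions. The version for algebraic fundamental groups follows in the same way from his theorem itself. Our main concern is the global situation.

Let $X$ be a connected smooth projective curve of genus $g$. Throughout the paper, $\cL$ is a line bundle on $X$ such that
\begin{equation}\label{hyp}
\begin{gathered}
\text{either }\cL=\omega_X\text{ and }g\ge3,\\
\text{or }\deg\cL\text{ is even and }\deg\cL\ge\max(2g+2,4).
\end{gathered}
\end{equation}
Let $\cM$ be the stack of Higgs bundles $(\cE,\varphi)$, where $\cE$ is a $G$-bundle on $X$ and $\varphi\in H^0(X,\Ad(\cE)\otimes\cL)$. Let $f:\cM\to\cA$ be the Hitchin fibration. For $d\in\pi_1(G)$, we write $\cM^d$ for the part of degree $d$, and $\Mss$ for its semistable locus.

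A point $a\in\cA$ determines a cameral cover $X_a\to X$. It also determines the regular centralizer group schemes $J_a$ and $\check J_a$ over $X$, attached to $G$ and $\check G$. We call $H^1(X,\check J_a)$ the \emph{dual Prym}. For general $a$, the Hitchin fibers of $G$ and $\check G$ are dual Picard stacks. This is due to Hausel and Thaddeus \cite{HT} in type $A$ and to Donagi and Pantev \cite{DP} in general. In particular, the torsion points of the dual Prym classify the cyclic coverings of a general Hitchin fiber.

\begin{problem}\label{prob}
Compute the fundamental groups of the singular Hitchin fibers. Are their coverings still governed by the dual Prym?
\end{problem}

This is the question that the expected extension of the duality to singular fibers raises for $\pi_1$; we do not know it as a published conjecture. For $\pi_0$ of the Prym, there are formulas of Ng\^o \cite[\S4.10]{Ngo} and of Hausel and Pauly \cite{HP}. For $GL_n$ and reduced spectral curves, Arinkin \cite{Ar} and Melo, Rapagnetta and Viviani \cite{MRV} proved autoduality of compactified Jacobians. Their results concern line bundles, and so do not see non-abelian coverings. See \cite{AF} for a partial extension of the duality for general $G$. At the other extreme, the fiber over $a=0$ is homotopy equivalent to $\Mss$, and one can compare with the fundamental group of the stack of $G$-bundles, computed in \cite{BMP}. We know of no earlier answer for arbitrary singular fibers, even for $GL_n$.

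We solve Problem \ref{prob} for all $G$ and all $a$. For $x\in X$, let $H_x$ be the centralizer of a semisimple element of $\fg$ with characteristic polynomial $a(x)$. Put $\Lambda_x=\pi_1(H_x)$. Outside a nonempty finite set $S\subset X$, these groups form a local system $\Lambda$ on $U=X-S$. There are residue maps at the points of $S$ (see \S\ref{ss:Pi}), and we define
\begin{equation}\label{defPi}
\Pi_a=\ker\Big(\res:H^1(U,\Lambda)\to\bigoplus_{x\in S}\Lambda_x\Big).
\end{equation}

\begin{theorem}[Global Main Theorem]\label{th:main}
For every $a\in\cA$ and $d\in\pi_1(G)$, the fiber $\Mss_a$ is nonempty and connected, and there is a canonical isomorphism
\[
\pi_1(\Mss_a)\cong\Pi_a .
\]
If $X_a$ is reduced, the same holds for the whole fiber $\cM^d_a$.
\end{theorem}

In particular, the fundamental group is abelian and does not depend on $d$. Let $\mu\subset\CC^\times$ be the group of all roots of unity.

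\begin{theorem}\label{th:dual}
For every $a\in\cA$ and $d\in\pi_1(G)$, there is a canonical isomorphism
\[
\Hom\big(\pi_1(\Mss_a),\mu\big)\cong H^1(X,\check J_a)_{\tors}.
\]
\end{theorem}

\subsection{Application}
In type $A$, the answer can be expressed through the spectral curve $C_a\to X$. This curve may be reducible or non-reduced.

\begin{cor}\label{c:A}
\begin{enumerate}
\item For $GL_n$, we have $\pi_1(\Mss_a)\cong H_1(C_a,\ZZ)$. The same holds for the fiber over $a$ of the coarse moduli space of semistable Higgs bundles, in every degree.
\item For $SL_n$, there is an exact sequence
\[
0\to\ZZ/m\to\pi_1(\Mss_a)\to H_1(C_a,\ZZ)\to H_1(X,\ZZ).
\]
Here $m$ is the greatest common divisor of the degrees over $X$ of the reduced irreducible components of $C_a$.
\item For $PGL_n$, the group $\pi_1(\Mss_a)$ is the cokernel of the transfer $H_1(X,\ZZ)\to H_1(C_a,\ZZ)$, in which sheets are counted with multiplicity.
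\end{enumerate}
\end{cor}

\subsection{Idea of the proof}
A Higgs bundle with characteristic polynomial $a$ is a section of a stack $\fX_a\to X$, whose fiber at $x$ is homotopy equivalent to $BH_x$. If we evaluate a loop of Higgs bundles at $x$ and let $x$ move over the curve, we sweep out a $3$-cycle in $\fX_a$. In \S\ref{s:Pi} we identify the third homology of $\fX_a$ with $\Pi_a$. This gives a map from $\pi_1$ to $\Pi_a$ that makes sense in families.

When $X_a$ is reduced, we combine the product formula with the exponential sequence. This presents $\cM_a$ as the quotient, by a commutative Lie group, of a vector space times a product of affine Springer fibers. Theorem \ref{th:loc} then shows that our map is an isomorphism (\S\ref{s:red}).

For arbitrary $a$, we replace the fiber by the preimage of a ball around $a$. Removing the non-elliptic locus from this ball changes neither side, since that locus has codimension at least three. This brings us back to reduced cameral curves (\S\ref{s:all}).

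\subsection{Convention}
Topological notions refer to the complex topology. The homotopy type of a quotient stack is that of the Borel construction, and an ind-variety has the direct limit topology. A map is a \emph{$1$-equivalence} if it induces an equivalence of fundamental groupoids. For a stack $\cY$ over $\cA$ and $B\subset\cA$, we write $\cY_B$ for the preimage of $B$. By GAGA, we identify algebraic and holomorphic torsors over $X$, also in families.

The letter $I$ denotes an arbitrary discrete divisible abelian group, so that $H^i(-,I)=\Hom(H_i(-,\ZZ),I)$. All our constructions are natural in $I$. An isomorphism $\Hom(A,I)\cong\Hom(A',I)$ that is natural in $I$ comes from a unique isomorphism of abelian groups $A'\cong A$.

\subsection{Notations for $G$}
Fix a maximal torus $T$ with Lie algebra $\ft$ and Weyl group $W$, and a Borel subgroup containing $T$. Let $\bI\subset G(\cO)$ be the corresponding Iwahori subgroup. Let $\fc=\ft/W$ be the adjoint quotient. A subscript $\cL$ denotes the twist by $\cL$ for the dilation action. Thus $\cA=H^0(X,\fc_\cL)$ and $X_a=X\times_{\fc_\cL}\ft_\cL$. The open set $\Ah\subset\cA$ consists of the generically regular semisimple sections; equivalently, of those for which $X_a$ is reduced. We identify the Hitchin bases and the cameral covers of $G$ and $\check G$ by a nondegenerate $W$-invariant form on $\ft$.

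\section{Affine Springer fibers}

In this section we prove Theorem \ref{th:loc}. Varieties may be reducible. We use the fact that a surjective morphism of projective varieties whose fibers are connected and simply connected is a $1$-equivalence \cite{Sm}.

\begin{lemma}\label{l:cyl}
Let $Y$ be a projective variety and $Y'\subset Y$ a closed subvariety. Suppose that $Y-Y'\cong\mathbb A^1\times Z$, with $Z$ smooth and irreducible. Then $Y'\to Y$ is a $1$-equivalence.
\end{lemma}

\begin{proof}
Choose a smooth projective compactification $\overline Z$ of $Z$. Let $E_0$ be the complement of $\mathbb A^1\times Z$ in $\mathbb P^1\times\overline Z$. By Hironaka's theorem, there is a sequence of blow-ups $\widetilde Y\to\mathbb P^1\times\overline Z$, with smooth centers lying over $E_0$, such that the inclusion of $\mathbb A^1\times Z$ in $Y$ extends to a morphism $\rho:\widetilde Y\to Y$. Let $E\subset\widetilde Y$ be the preimage of $E_0$.

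Over $\mathbb A^1\times Z$, the morphism $\rho$ has a section with dense image, so it is an isomorphism there. Hence $E=\rho^{-1}(Y')$, and $Y$ is the topological pushout $Y'\cup_E\widetilde Y$. The pair $(\widetilde Y,E)$ can be triangulated.

Both $\widetilde Y\to\overline Z$ and $E\to E_0\to\overline Z$ are compositions of surjections whose fibers are points or projective spaces. They are therefore $1$-equivalences, and so is $E\to\widetilde Y$. The lemma follows from van Kampen's theorem.
\end{proof}

In particular, a projective variety paved by affine spaces has simply connected components.

\begin{prop}[cf. \cite{Ho}]\label{p:Ga}
If $\Ga$ acts on a projective variety $Y$, then $Y^{\Ga}\to Y$ is a $1$-equivalence.
\end{prop}

\begin{proof}
Suppose that the action is nontrivial. Points that are not fixed have trivial stabilizer. By Rosenlicht's theorem, some nonempty invariant open subset of $Y$ is a $\Ga$-torsor over a smooth irreducible affine variety $Z$. Such a torsor is trivial. Its complement $Y'$ is invariant and contains $Y^{\Ga}$. Apply Lemma \ref{l:cyl} and noetherian induction.
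\end{proof}

\subsection{Proof of Theorem \ref{th:loc}}\label{ss:pfloc}
We may assume that $\bP\supset\bI$ and that $\Spr_{\bP,\gamma}$ is nonempty. After conjugation, $\gamma\in\Lie\bI$ and the semisimple part $s$ of $\gamma(0)$ lies in $\ft$. Let $H$ be the centralizer of $s$, with Lie algebra $\fh$. The map $G\times^H\fh\to\fg$ is \'etale at $(1,\gamma(0))$. Conjugating by an element of $G(\cO)$ congruent to $1$ modulo $t$, we may therefore assume that $\gamma\in\fh(\cO)$.

Write $\gamma=s+\gamma'$. Then $\gamma'$ commutes with $s$ and lies in the pro-nilpotent radical of $\Lie\bI$. Let $T_s\subset T$ be the smallest subtorus whose Lie algebra contains $s$. Its centralizer is $H$.

Let $Y\subset\Fl_\bP$ be a closed finite union of $\bI$-orbits. The group $\bI$ acts on $Y$ through a linear algebraic group, in whose Lie algebra $s+\gamma'$ is a Jordan decomposition. A point of $Y$ lies in $\Spr_{\bP,\gamma}$ if and only if the Lie algebra of its stabilizer contains $\gamma$. This happens if and only if it contains both $s$ and $\gamma'$. Hence
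\[
\Spr_{\bP,\gamma}\cap Y=(Y^{T_s})^{\Ga},
\]
where $u\in\Ga$ acts by $\exp(u\gamma')$. The Bruhat cells are linear representations of $T$, so $Y^{T_s}$ is paved by affine spaces. Apply Proposition \ref{p:Ga} and take the union over $Y$. We find that
\begin{equation}\label{oneeq}
\Spr_{\bP,\gamma}\hookrightarrow\Fl_\bP^{T_s}
\end{equation}
is a $1$-equivalence, and that both sides have simply connected components. \qed

\subsection{Connected components}\label{ss:pi0}
For $\bP=G(\cO)$ we write $\Gr_\gamma$ for the affine Springer fiber. The right side of \eqref{oneeq} is then the affine Grassmannian of $H$. Therefore
\begin{equation}\label{pi0}
\pi_0(\Gr_\gamma)=\pi_0(H(F)/H(\cO))=\pi_1(H).
\end{equation}
Suppose that $\gamma$ is regular semisimple and given by a convergent series. The conjugation in \S\ref{ss:pfloc} can then be chosen convergent. The centralizer of $\gamma$ is contained in $H(F)$. A convergent element of this centralizer acts on \eqref{pi0} by translation by the homotopy class of its restriction to a small circle.

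\section{The group $\Pi_a$ and the dual Prym}\label{s:Pi}

In this section $a\in\cA$ is arbitrary. We give cohomological descriptions of $\Pi_a$, and construct the map that compares it with the fundamental group.

\subsection{The residue maps}\label{ss:Pi}
For $\tilde x\in X_a$ over $x\in X$, let $H_{\tilde x}\supset T$ be the Levi subgroup whose roots are those that vanish at $\tilde x$. Then
\[
\pi_1(H_{\tilde x})=\xcoch(T)/\langle\alpha^\vee\mid\alpha(\tilde x)=0\rangle .
\]
The stabilizer of $\tilde x$ in $W$ is the Weyl group of $H_{\tilde x}$, which acts trivially on this quotient. So the quotient depends only on $x$, and this is the group $\Lambda_x$.

For $\tilde y$ near $\tilde x$ we have $H_{\tilde y}\subset H_{\tilde x}$. This gives a canonical surjection $\Lambda_y\to\Lambda_x$ for $y$ near $x$. For all but finitely many $x$, these maps are isomorphisms. Let $S$ be a nonempty finite set containing the exceptions, and let $\Lambda$ be the resulting local system on $U=X-S$. For $x\in S$ and a small punctured disc $D_x^*$ around $x$, the component of $\res$ at $x$ is
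\[
H^1(U,\Lambda)\to H^1(D_x^*,\Lambda)\to H^1(D_x^*,\Lambda_x)=\Lambda_x .
\]

\subsection{The sheaf $\cZ_a$}
Let $\cZ_a$ be the sheaf on $X$ whose sections over an open set are the $W$-equivariant locally constant functions $\kappa$ from its preimage in $X_a$ to $\Hom(\xcoch(T),I)$ such that
\begin{equation}\label{cond}
\kappa(\tilde x)\text{ is trivial on }\alpha^\vee\quad\text{whenever }\alpha(\tilde x)=0 .
\end{equation}
Its stalk at $x$ is $\Hom(\Lambda_x,I)$.

\begin{lemma}\label{l:Z}
We have $H^0(X,\cZ_a)=\Hom(\pi_1(G),I)$ and $H^1(X,\cZ_a)=\Hom(\Pi_a,I)$. The cokernel of $\res$ is $\pi_1(G)$.
\end{lemma}

\begin{proof}
Each root is a section of the pullback of $\cL$ to $X_a$. Since $\deg\cL>0$, it has a zero on every connected component. By \eqref{cond}, a global section $\kappa$ therefore takes values in $\Hom(\pi_1(G),I)$. As $W$ acts trivially on this group, $\kappa$ descends to $X$ and is constant. This proves the first statement.

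Now consider the exact sequence
\[
0\to H^0(X,\cZ_a)\to\bigoplus_{x\in S}\Hom(\Lambda_x,I)\to H^1_c(U,\cZ_a)\to H^1(X,\cZ_a)\to0 .
\]
By Poincar\'e duality, the third term is $\Hom(H^1(U,\Lambda),I)$, and the middle map is the transpose of $\res$ up to sign. The other statements follow.
\end{proof}

In particular, $\Pi_a$ does not depend on $S$.

\begin{lemma}\label{l:dual}
For $I=\mu$ we have $H^1(X,\cZ_a)=H^1(X,\check J_a)_\tors$.
\end{lemma}

\begin{proof}
By \cite{DG} and \cite[Proposition 2.4.7]{Ngo}, $\check J_a$ is the sheaf of $W$-equivariant morphisms $\kappa$ from the cameral cover to $\check T$ such that $\alpha^\vee(\kappa(\tilde x))=1$ whenever $\alpha(\tilde x)=0$. A section killed by $N$ takes values in the finite \'etale group $\check T[N]$, so it is locally constant. Hence $\cZ_a$ is the torsion subsheaf of $\check J_a$. It is a union of constructible sheaves of finite groups, so its \'etale and analytic cohomology agree.

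The fiberwise neutral component of $\check J_a$ is a divisible \'etale sheaf, and the quotient by it is torsion. So $0\to\cZ_a\to\check J_a\to\check J_a\otimes\QQ\to0$ is exact. \'Etale cohomology commutes with $\otimes\QQ$, and we get
\[
0\to H^0(X,\check J_a)\otimes\QQ/\ZZ\to H^1(X,\cZ_a)\to H^1(X,\check J_a)_\tors\to0 .
\]
The group $H^0(X,\check J_a)$ is a commutative linear algebraic group, hence an extension of a finite group by a divisible one. So the first term vanishes.
\end{proof}

\subsection{The stack $\fX$}
Using the evaluation map $X\times\cA\to\fc_\cL$, define
\[
\fX=(X\times\cA)\times_{\fc_\cL}[\fg_\cL/G].
\]
Since $\cL$ is globally generated, the evaluation map is smooth, and so $\fX$ is smooth. Since $\fg\to\fc$ is flat, the projection $p:\fX\to\cA$ is flat. The good moduli space of $\fX$ is $X\times\cA$.

\begin{lemma}\label{l:X}
The map $\fX_a\to X\times BG$ induces an isomorphism on $H^i(-,I)$ for $i\le2$. Moreover,
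\[
H^3(\fX_a,I)=H^1(X,\cZ_a)=\Hom(\Pi_a,I).
\]
\end{lemma}

\begin{proof}
Let $q:\fX_a\to X$ be the projection. By Proposition \ref{p:bc}, the stalks of $R^iq_*I$ are the cohomology groups of the fibers. By the Jordan decomposition, the fiber at $x$ is the quotient by $H_x$ of the nilpotent cone of $H_x$. It is thus homotopy equivalent to $BH_x$.

The space $BH_x$ is simply connected, with $\pi_2=\Lambda_x$ and $\pi_3=0$. By the Hurewicz theorem, its homology groups in degrees $0,1,2,3$ are $\ZZ,0,\Lambda_x,0$. Hence $q_*I=I$ and $R^1q_*I=R^3q_*I=0$.

The map $[\ft/T]\to[\fg/G]$ gives a map $X_a\times BT\to\fX_a$. Pullback along it sends $R^2q_*I$ to the sheaf of locally constant functions from $X_a$ to $H^2(BT,I)=\Hom(\xcoch(T),I)$. On stalks this is an isomorphism onto $\cZ_a$. Now use the Leray spectral sequence and Lemma \ref{l:Z}.
\end{proof}

\subsection{Definition of the map $\theta$}
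The universal Higgs bundle is a morphism $X\times\cM\to\fX$ over $X\times\cA$. Let $B\subset\cA$ be a point or an open subset. Pullback followed by integration over $X$ gives
\[
\theta_B:H^3(\fX_B,I)\to H^3(X\times\cM_B,I)\to H^1(\cM_B,I).
\]
These maps commute with restriction in $B$. We keep the notation $\theta_B$ after restricting to an open substack of $\cM$. By Lemma \ref{l:X}, Theorem \ref{th:main} will follow once we show that the fiber in question is nonempty and connected, that its fundamental group is abelian, and that $\theta_a$ is an isomorphism for it.

\section{From local to global}\label{s:red}

In this section we fix $a\in\Ah$ and prove the following.

\begin{prop}\label{p:red}
For every $d$, the stack $\cM^d_a$ is nonempty and connected, and its fundamental group is abelian. The map $\theta_a:H^3(\fX_a,I)\to H^1(\cM^d_a,I)$ is an isomorphism.
\end{prop}

\subsection{Product formula}
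Write $J=J_a$. The section $a$ is regular semisimple over $U$, and $J|_U$ is a torus with cocharacter local system $\Lambda$. Let $\cP_a$ be the Picard stack of $J$-torsors on $X$. Choose a square root of $\cL$. The Kostant section then gives a base point of $\cM_a$.

For $x\in S$, let $F_x$ and $\cO_x$ be the completed local field and ring. Let $\gamma_x\in\fg(\cO_x)$ be the Higgs field of the base point in a local trivialization. Put
\[
Y=\prod_{x\in S}\Gr_{\gamma_x},\qquad P=\prod_{x\in S}J(F_x)/J(\cO_x),
\]
both with their reduced structures. They are locally of finite type, and $P$ is a commutative group acting on $Y$. Gluing gives a homomorphism $\iota:P\to\cP_a$ and a morphism
\begin{equation}\label{prod}
\cP_a\times^{P}Y\to\cM_a .
\end{equation}
The product formula says that \eqref{prod} is representable and is a universal homeomorphism. This is \cite[Proposition 4.15.1]{Ngo} for anisotropic $a$, and \cite[Theorem 4.3.8]{BC} for all $a\in\Ah$. Being locally of finite type, \eqref{prod} is then finite. It therefore identifies the underlying topological stacks.

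\subsection{The exponential sequence}
Let $X_a^\flat$ be the normalization of $X_a$. Let $\fj^\flat$ be the sheaf on $X$ of $W$-equivariant holomorphic maps from $X_a^\flat$ to $\ft$. It contains $\Lie J$, with equality over $U$.

Fix $z\in S$ and put $\fj=(\Lie J)(-z)$. This twist removes automorphisms, like the rigidification at a point in \cite{Yun}. Indeed, a global section of $\fj$ is locally constant on $X_a^\flat$ and vanishes above $z$. So $H^0(X,\fj)=0$.

Let $j:U\to X$ be the inclusion. Let $\cT$ be the sheaf on $X$ of holomorphic sections of $J|_U$ that are meromorphic along $S$. We have a map $\exp:\fj^\flat\to\cT$, normalized so that its kernel over $U$ is $\Lambda$. Two-term complexes will be placed in degrees $0$ and $1$.

\begin{lemma}\label{l:exp}
The adjunction map $[\fj^\flat\xrightarrow{\exp}\cT]\to Rj_*\Lambda$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
We check the stalks at $x\in S$. A section of $\Lambda$ over $D_x^*$ is constant on each branch of $X_a^\flat$, so it extends to a section of $\fj^\flat$. This settles degree $0$.

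In degree $1$, the map sends $\tau\in\cT_x$ to the obstruction $\partial\tau\in H^1(D_x^*,\Lambda)$ to the existence of a logarithm. Let $u$ be a coordinate on a branch of $X_a^\flat$ over $x$. If $\partial\tau=0$, then $\tau=\exp\xi$ on $D_x^*$. On the branch, each character of $T$ takes $\tau$ to a meromorphic function of $u$ with winding number zero. Such a function is a unit at $u=0$. Hence $\xi\in\fj^\flat_x$, which proves injectivity.

The group $H^1(D_x^*,\Lambda)$ is the group of coinvariants of the local monodromy on $\xcoch(T)$. The class of $\lambda\in\xcoch(T)$ is obtained by applying $\partial$ to the norm of $u^\lambda$. This proves surjectivity. Both sides vanish in higher degrees.
\end{proof}

\subsection{Uniformization of $\cM_a$}
Let $V=H^1(X,\fj)$. The exponential map $\Lie J\to J$ gives a holomorphic homomorphism $e:V\to\cP_a$. It is a submersion, because $V\to H^1(X,\Lie J)$ is onto. Let $\Gamma$ be the fiber over the trivial torsor of
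\begin{equation}\label{eiota}
e\cdot\iota:V\times P\to\cP_a .
\end{equation}
This is a commutative complex Lie group.

\begin{lemma}\label{l:Gamma}
The map \eqref{eiota} is surjective, and $\pi_0(\Gamma)=H^1(U,\Lambda)$. This group acts on $\pi_0(Y)=\bigoplus_{x\in S}\Lambda_x$ by translation through $\pm\res$.
\end{lemma}

\begin{proof}
Since $J$ is smooth, every element of $J(F_x)/J(\cO_x)$ has a convergent representative. Thus $P=H^0(X,\cT/J)$ classifies $J$-torsors together with a trivialization of the induced $\cT$-torsor. A $\fj$-torsor has no nontrivial automorphisms. So a point of $\Gamma$ is an isomorphism class of pairs $(v,\tau)$, where $v$ is a $\fj$-torsor and $\tau$ trivializes the induced $\cT$-torsor. In other words,
\[
\Gamma=H^1(X,\mathcal C),\qquad\mathcal C=[\fj\xrightarrow{\exp}\cT].
\]
The sheaf $\fj^\flat/\fj$ is supported on $S$. By Lemma \ref{l:exp}, we obtain an exact sequence
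\begin{equation}\label{Gseq}
H^0(X,\fj^\flat/\fj)\to\Gamma\to H^1(U,\Lambda)\to0,
\end{equation}
and $H^2(X,\mathcal C)=H^2(U,\Lambda)=0$. The last vanishing shows that $V\to H^1(X,\cT)$ is onto. Hence every $J$-torsor lies in the image of $\iota$ after a twist by some $e(v)$, and \eqref{eiota} is surjective.

The first map in \eqref{Gseq} is a holomorphic homomorphism from a vector space, and its cokernel is countable. Its image is therefore the neutral component of $\Gamma$. This computes $\pi_0(\Gamma)$. Concretely, the class $[v,\tau]\in H^1(U,\Lambda)$ is the $\Lambda$-torsor of sections of $v|_U$ that lift $\tau$.

Trivialize $v$ near $x\in S$. Then $\tau$ becomes an element $\tau_x\in\cT_x$, and the component at $x$ of the image of $(v,\tau)$ in $P$ is $\tau_x^{\pm1}$. The restriction of $[v,\tau]$ to $D_x^*$ is $\partial\tau_x$. Embed $J|_{D^*_x}$ in $H_x$ as in \S\ref{ss:pi0}. On the fundamental groups of the fibers, this embedding induces the maps $\Lambda_y\to\Lambda_x$ of \S\ref{ss:Pi}. So the image of $\partial\tau_x$ in $H^1(D_x^*,\Lambda_x)=\Lambda_x$ is the obstruction to lifting $\tau_x$ to the universal cover of $H_x$. This obstruction is the homotopy class of $\tau_x$. The last statement now follows from \S\ref{ss:pi0}.
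\end{proof}

Here and below, the signs depend only on conventions.

\subsection{Proof of Proposition \ref{p:red}}
By Lemma \ref{l:Gamma} we have $\cP_a=[(V\times P)/\Gamma]$. The product formula becomes an equivalence of topological stacks
\[
\cM_a\cong[(V\times Y)/\Gamma].
\]
By Theorem \ref{th:loc}, the components of $V\times Y$ are simply connected. Consider the homotopy sequence of $V\times Y\to\cM_a\to B\Gamma$. It shows that $\pi_0(\cM_a)$ is the set of orbits of $\pi_0(\Gamma)$ on $\pi_0(Y)$, and that the fundamental group of each component is the corresponding stabilizer.

By Lemma \ref{l:Gamma}, every stabilizer is $\ker(\res)=\Pi_a$. By Lemma \ref{l:Z}, the set of orbits is a torsor under $\pi_1(G)$. A modification at $x$ of class $\lambda\in\Lambda_x$ changes the degree of a $G$-bundle by the image of $\lambda$ in $\pi_1(G)$. So the components of $\cM_a$ are exactly the $\cM^d_a$, and we have an isomorphism
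\begin{equation}\label{iso}
\pi_1(\cM^d_a)\xrightarrow{\sim}\Pi_a\subset H^1(U,\Lambda).
\end{equation}

It remains to check that $\theta_a$ is the transpose of \eqref{iso}, up to sign. Over $U$, the Kostant section identifies $\fX_a$ with the classifying stack of $J|_U$. Let $c\in H^2(\fX_a|_U,\Lambda)$ be the universal Chern class. By the proof of Lemma \ref{l:X}, the surjection $H^1_c(U,\cZ_a)\to H^3(\fX_a,I)$ sends $\eta$ to the extension by zero of $q^*\eta\cup c$.

A loop $\ell$ in $\cM^d_a$ gives a topological $J$-torsor on $U\times S^1$. Let $c(\ell)\in H^1(U,\Lambda)$ be the integral over $S^1$ of its Chern class. By the previous paragraph, $\theta_a(\eta)$ takes the value $\pm\langle\eta,c(\ell)\rangle$ on $\ell$.

Represent $\ell$ by a path in $V\times Y$ whose endpoints differ by $(v,\tau)\in\Gamma$. The coordinate in $Y$ does not affect the Higgs bundle over $U$. So along this path, the $J$-torsor on $U$ is induced from a $\Lie J$-torsor. The two ends are glued by $\tau$. The Chern class is the obstruction to lifting a $J$-torsor to a $\Lie J$-torsor. Hence $c(\ell)$ is, up to sign, the obstruction to lifting the gluing, which is $[v,\tau]$. This is also the image of $\ell$ under \eqref{iso}. \qed

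\section{Proof of the global main theorem}\label{s:all}

Fix $d$ and write $\cN=\Mss$. This is a quotient stack of finite type. It has a good moduli space, which is proper over $\cA$; see \cite{Fa} and \cite[\S2.8]{Sch}. So Proposition \ref{p:bc} applies to both $f:\cN\to\cA$ and $p:\fX\to\cA$.

\subsection{The elliptic locus}
Let $\Ae\subset\Ah$ be the complement of the closures of the images of the Hitchin bases $\cA_M$, where $M$ runs over the maximal proper Levi subgroups. A Higgs bundle over $\Ae$ has no reduction to a proper parabolic subgroup, so it is stable. Thus $\cN_b=\cM^d_b$ for $b\in\Ae$.

\begin{lemma}\label{l:codim}
The stack $\cN$ is a local complete intersection, and it is smooth over $\Ae$. The closed set $\cA-\Ae$ has codimension at least $3$ in $\cA$, and so do its preimages in $\cN$ and in $\fX$.
\end{lemma}

Here ``smooth over $\Ae$'' means that the open substack $\cN_{\Ae}$ is smooth over $\CC$.

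\begin{proof}
By \eqref{hyp}, there is a divisor $\Sigma$ of three distinct points such that $H^0(X,\cL)\to\cL|_\Sigma$ is onto. The same then holds for all positive powers of $\cL$, so the evaluation map $\cA\to\fc^3$ is smooth. It sends $\cA-\Ah$ into the product of the three discriminant divisors. Hence $\cA-\Ah$ has codimension at least $3$.

Let $M$ be a maximal proper Levi subgroup, and write $\dim G-\dim M=2n$ with $n\ge1$. By Riemann--Roch, $\dim\cA-\dim\cA_M$ equals $2n(g-1)-1$ if $\cL=\omega_X$, and $n\deg\cL$ otherwise. Both numbers are at least $3$. This proves the estimate in $\cA$. The estimate in $\fX$ follows from the flatness of $p$.

Suppose that $\cL=\omega_X$. For semisimple $G$, the stack $\cM$ is a local complete intersection and $f$ is flat \cite[Proposition 2.2.4]{BD}. The obstruction space at a Higgs bundle is dual to the space of its infinitesimal automorphisms, so it vanishes at stable points. For reductive $G$ with center $Z$, use the smooth morphism $\cM\to\cM_{G/Z}\times H^0(X,\omega_X\otimes\Lie Z)$.

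Now suppose that $\deg\cL\ge2g+2$. The obstruction space of the evaluation map $\cN\to[\fg/G]^3$ at $(\cE,\varphi)$ is dual to
\[
\{\psi\in H^0(X,\Ad(\cE)\otimes\omega_X\otimes\cL^{-1}(\Sigma))\mid[\varphi,\psi]=0\}.
\]
A nonzero $\psi$ would give a $\varphi$-stable line subsheaf of $\Ad(\cE)$ of degree $\deg\cL-2g-1>0$. This is impossible, because the adjoint Higgs bundle is semistable of degree zero. So the evaluation map is smooth. Hence $\cN$ is smooth, and the preimage of $\cA-\Ah$ has codimension at least $3$. Over $\Ah$ the map $f$ is flat \cite[\S4.16]{Ngo}, which gives the estimate over $\Ah-\Ae$.
\end{proof}

In the next three lemmas, $B\subset\cA$ is an open ball and $B'=B\cap\Ae$. By Lemma \ref{l:codim}, $B'$ is connected and simply connected. Its cohomology with constant coefficients vanishes in degrees $1$ to $4$.

\begin{lemma}\label{l:purity}
The inclusion $\cN_{B'}\to\cN_B$ is a $1$-equivalence. The restriction map $H^3(\fX_B,I)\to H^3(\fX_{B'},I)$ is an isomorphism.
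\end{lemma}

\begin{proof}
The second statement holds because $\fX$ is smooth and we remove a closed substack of real codimension at least $6$.

For the first, we must show that restriction is an equivalence on covering spaces. By descent, this can be checked on smooth charts. Choose a Whitney stratification of a chart such that the removed set is a union of strata. Put these strata back in order of decreasing dimension. At each step, a normal slice to the stratum is a complete intersection germ of some dimension $c\ge3$. By Hamm's theorem \cite{Ha}, the link of such a germ is $(c-2)$-connected, hence connected and simply connected. So coverings and their morphisms extend uniquely across the stratum.
\end{proof}

\begin{lemma}\label{l:thetaB}
The stack $\cN_B$ is nonempty and connected, and $\theta_B:H^3(\fX_B,I)\to H^1(\cN_B,I)$ is an isomorphism.
\end{lemma}

\begin{proof}
By Lemma \ref{l:purity}, we may replace $B$ by $B'$. The maps $\theta$ define a morphism of sheaves $R^3p_*I\to R^1f_*I$ on $B'$. By Proposition \ref{p:bc}, its stalk at $b$ is $\theta_b$. By Proposition \ref{p:red}, it is an isomorphism. The same two propositions give $f_*I=I$ on $B'$, so $\cN_{B'}$ is nonempty and connected.

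By Lemma \ref{l:X}, the sheaves $R^ip_*I$ are constant for $i\le2$. In view of the cohomology of $B'$, the edge maps of the two Leray spectral sequences are isomorphisms:
\[
H^3(\fX_{B'},I)\xrightarrow{\sim}H^0(B',R^3p_*I),\qquad
H^1(\cN_{B'},I)\xrightarrow{\sim}H^0(B',R^1f_*I).
\]
They are given by restriction to small open sets, so they commute with $\theta$.
\end{proof}

\begin{lemma}\label{l:ab}
The group $\pi_1(\cN_B)$ is abelian.
\end{lemma}

\begin{proof}
We follow the argument of Nori \cite[Lemma 1.5]{No}. Apply generic topological triviality \cite[Corollaire 5.1]{Ve} to a presentation of $\cN$ as a quotient. It gives a subset $B^\circ\subset B'$, the complement of a proper algebraic subset, and for $b\in B^\circ$ an exact sequence
\[
\pi_1(\cN_b)\to\pi_1(\cN_{B^\circ})\to\pi_1(B^\circ)\to1 .
\]
Since $\cN_{B'}$ is smooth and connected, $\pi_1(\cN_{B^\circ})\to\pi_1(\cN_{B'})$ is onto. So the image $N$ of $\pi_1(\cN_b)$ in $\pi_1(\cN_{B'})$ is normal, and $\pi_1(\cN_{B'})/N$ is a quotient of $\pi_1(B^\circ)$. As $B'$ is simply connected, $\pi_1(B^\circ)$ is normally generated by small loops around the divisorial components of $B'-B^\circ$.

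The Picard stacks $\cP_b$ form a smooth stack over $\Ae$, and this stack maps to $\cM$ by acting on the Kostant section. The image of $\cP_b$ contains bundles of every degree. Indeed, at a point where $b$ is regular semisimple, we can modify by any cocharacter of $T$. Hence $\cN_{B'}\to B'$ has a local section near every point. The small loops above therefore lift to loops that are contractible in $\cN_{B'}$.

It follows that $N=\pi_1(\cN_{B'})=\pi_1(\cN_B)$. The group $N$ is abelian by Proposition \ref{p:red}.
\end{proof}

\subsection{Conclusion of the proof of Theorems \ref{th:main} and \ref{th:dual}}
Let $B$ run over the balls centered at $a$. By Proposition \ref{p:bc}(1) and Lemma \ref{l:thetaB}, the fiber $\cN_a$ is nonempty and connected, and $\theta_a=\varinjlim_B\theta_B$ is an isomorphism.

By Proposition \ref{p:bc}(2), the universal covering of $\cN_a$ extends to a $\pi_1(\cN_a)$-torsor over some $\cN_B$. Hence $\pi_1(\cN_a)\to\pi_1(\cN_B)$ is injective, and $\pi_1(\cN_a)$ is abelian by Lemma \ref{l:ab}. Lemma \ref{l:X} now gives $\pi_1(\cN_a)\cong\Pi_a$. The statement on $\cM_a^d$ was proved in Proposition \ref{p:red}. This proves Theorem \ref{th:main}.

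Theorem \ref{th:dual} follows from Theorem \ref{th:main} and Lemmas \ref{l:Z} and \ref{l:dual}. \qed

\subsection{Proof of Corollary \ref{c:A}}
Let $\pi:C_a\to X$ be the spectral cover. For $GL_n$, the group $\Lambda_x$ is free on the set $\pi^{-1}(x)$, and $\cZ_a=\pi_*I$. So $H^1(X,\cZ_a)=H^1(C_a,I)$, and $\Pi_a=H_1(C_a,\ZZ)$ by Lemma \ref{l:Z}. The automorphism group of a Higgs vector bundle is the group of units of a finite-dimensional algebra, so it is connected. The statement on the coarse moduli space then follows from Proposition \ref{p:bc}(3).

For $SL_n$ and $PGL_n$ respectively, we have exact sequences
\[
0\to I\to\pi_*I\to\cZ_a\to0,\qquad
0\to\cZ_a\to\pi_*I\xrightarrow{\mathrm{tr}}I\to0 .
\]
The first gives the exact sequence
\[
H_2(C_a,\ZZ)\to H_2(X,\ZZ)\to\Pi_a\to H_1(C_a,\ZZ)\to H_1(X,\ZZ),
\]
which is (2). In the second, the trace is onto on global sections because $I$ is divisible. So $H^1(X,\cZ_a)$ is the kernel of the trace $H^1(C_a,I)\to H^1(X,I)$, which is (3). \qed

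\appendix

\section{Base change for stacks with good moduli spaces}

The stacks in this paper need not be proper over the base. We record why proper base change still applies to them.

\begin{prop}\label{p:bc}
Let $\cY$ be a stack of finite type over $\CC$ with affine diagonal and good moduli space $q:\cY\to Y$. Let $Y\to A$ be a proper morphism to a variety. Let $a\in A$, and let $B$ run over the open neighborhoods of $a$.
\begin{enumerate}
\item We have $\varinjlim_BH^i(\cY_B,I)\cong H^i(\cY_a,I)$ for all $i$.
\item For every discrete group $Q$, the groupoid of $Q$-torsors on $\cY_a$ is the direct limit of the groupoids of $Q$-torsors on the $\cY_B$.
\item If all closed points of $\cY_a$ have connected stabilizers, then $\cY_a\to Y_a$ is a $1$-equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite[Theorem 4.12]{AHR}, \'etale locally on $Y$ the map $q$ has the form $[R/H]\to R/\!/H$, with $R$ affine and $H$ reductive. Let $K\subset H$ be a maximal compact subgroup. By the theorem of Neeman and Schwarz \cite{Ne,Sw}, the Kempf--Ness set $R_0\subset R$ is proper over $R/\!/H$. Moreover, $R$ has a $K$-equivariant deformation retraction onto $R_0$ that preserves the fibers over $R/\!/H$.

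Hence over every subset of $R/\!/H$, the stack $[R/H]$ has the homotopy type of the corresponding part of $(R_0\times EK)/K$. In any fixed range of degrees we may replace $EK$ by a compact Stiefel manifold. The resulting space is proper over $R/\!/H$.

Topological proper base change now applies. It shows that the sheaves $R^iq_*I$, and the direct image under $q$ of the stack of $Q$-torsors, commute with restriction to closed subvarieties of $Y$; this can be checked on stalks. Since $Y_a$ is compact and the $Y_B$ form a fundamental system of its neighborhoods, (1) and (2) follow.

A fiber of $R_0\to R/\!/H$ is a single $K$-orbit, and its stabilizer is a maximal compact subgroup of the stabilizer of the closed $H$-orbit. Under the hypothesis of (3), the fibers of $q$ over $Y_a$ are therefore connected and simply connected. By the base change property just proved, pullback from $Y_a$ to $\cY_a$ is an equivalence on $Q$-torsors for every $Q$.
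\end{proof}

\end{document}
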